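\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Entire solutions in almost periodic media]{Critical fronts and entire solutions of Fisher--KPP equations in almost periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional Fisher--KPP equation with almost periodic coefficients, in the regime where Nadin and Rossi constructed transition fronts. For every speed in their range, including the minimal one, we prove that the front is unique up to a shift in time. The front with minimal speed is almost periodic and attracts all solutions with steep initial data. We also classify all entire solutions between $0$ and $1$, which proves the analogue of the Hamel--Nadirashvili conjecture for these media. No arithmetic condition on the frequencies and no almost periodic principal eigenfunction is required.
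\end{abstract}

\keywords{Almost periodic media, generalized principal eigenvalue, critical front, entire solution}
\maketitle

\section{Introduction}

This paper is about the solutions $0\le u\le1$ of
\begin{equation}\label{eq}
u_t=(a(x)u_x)_x+c(x)u(1-u),\qquad x\in\R,
\end{equation}
where $a$ and $c$ are positive almost periodic functions. Our aim is to find all \emph{entire} solutions, that is, those defined for every $t\in\R$, and to understand the slowest front.

For constant coefficients the equation goes back to Fisher \cite{F} and to Kolmogorov, Petrovsky and Piskunov \cite{KPP}. There is a traveling wave for each speed $w\ge w^*$, and the solution issued from a step function approaches the slowest one. Bramson \cite{Br} determined all the initial data with this behavior. Hamel and Nadirashvili \cite{HN} constructed entire solutions by superposing waves according to a measure, and conjectured that these solutions and their limits are the only ones. Hamel and Rossi \cite{HR} proved that a transition front with mean speed $w>w^*$ is a traveling wave, and conjectured the same for $w=w^*$. In both problems the difficulty lies at the minimal speed. The conjecture of \cite{HN} is the subject of a recent preprint of Guo, Wang and Zhou \cite{GWZ}.

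In periodic media, traveling waves are replaced by pulsating fronts \cite{BH1}. These are unique for each speed \cite{HRq}, and the slowest one attracts steep data \cite{DGM,HNRR}.

Much less is known without periodicity. Transition fronts in the sense of Berestycki and Hamel \cite{BH2} may fail to exist \cite{NRRZ}. Under a spectral condition, Zlato\v s \cite{Z} obtained fronts and other entire solutions from positive solutions of the linearized equation. Nadin \cite{N} constructed a steepest entire solution in general media. In almost periodic media, Berestycki and Nadin \cite{BN} proved that a spreading speed $w^*$ exists. Nadin and Rossi \cite{NR} then found a second threshold $\overline w\in[w^*,\infty]$ and constructed a transition front for each mean speed $w\in[w^*,\overline w)$. For $w>w^*$ their fronts inherit the almost periodicity of the medium, in the spirit of Matano's definition of a traveling wave \cite{Ma}. For $w=w^*$ this was left open, and the same case is left open for lattices in \cite{LWZZ}. An upper bound for the mean speed and fronts of unbounded width are studied in \cite{LXZZ}. To our knowledge, neither uniqueness at the minimal speed nor a classification of entire solutions was known in almost periodic media.

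The obstacle is a small divisor problem. In the periodic case the tail of the critical front is given by the derivative of a Floquet solution with respect to the spectral parameter. In the almost periodic case this derivative involves the primitive of an almost periodic function with mean zero, which can be unbounded.

In this paper we solve these problems whenever the interval $[w^*,\overline w)$ is nonempty. We state our linear estimates in the framework used by Liang and Zhou \cite{LZ}, following \cite{BN}, for spreading speeds of nonlocal equations. One defines lower and upper generalized principal eigenvalues by test functions bounded away from $0$ and $\infty$. A discounted equation shows that they coincide in almost periodic media, and their common value $H(p)$ is even for a symmetric operator. Since the test functions are bounded, $H(p)$ controls the linear flow \emph{uniformly in space}. We apply this to exponential weights attached to the unknown position of a front, so that the position is needed only up to sublinear errors. This gives a Liouville theorem for the linear equation $v_t=(av_x)_x+c(1-u)v$, where $u$ is a critical front. All our results rest on that theorem.

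We borrow three further ideas. Time shifts are treated by the Harnack inequality as in Kor\'anyi and Taylor \cite{KT}. Solutions are compared by their steepness as in \cite{KPP,DGM,N}. Nonlinear solutions are built from linear ones as in \cite{HN,Z} and in the theory of moderate solutions \cite{Dy}.

\section{Preliminaries: definitions, notation and results}

Throughout, $a$, $a'$ and $c$ are almost periodic in the sense of Bohr, $\inf a>0$ and $\inf c>0$. The \emph{hull} $\cH$ is the closure of the translates of $(a,c)$ in $C^1_b(\R)\times C_b(\R)$. It is compact. Each $g\in\cH$ defines an equation of the form \eqref{eq}, and $g\cdot y$ denotes $g(\cdot+y)$. Solutions of \eqref{eq} always take values in $[0,1]$. An entire solution is \emph{nontrivial} if it is neither $0$ nor $1$, and then $0<u<1$.

Let $L\phi=(a\phi')'+c\phi$ and
$$\lambda_1=\inf\{\lambda:\ L\phi\le\lambda\phi\text{ for some }\phi>0\}\ge\inf c.$$
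We recall some facts from \cite{NR}; see also \cite{JM}. For $\gamma>\lambda_1$ there are unique positive solutions $\phi^\pm_\gamma$ of $L\phi=\gamma\phi$ with $\phi_\gamma^\pm(0)=1$ and $\phi^\pm_\gamma(\pm\infty)=0$. Their logarithmic derivatives are almost periodic, with mean values $\mp\mu(\gamma)$. (The two means are opposite because $\phi^+_\gamma\phi^-_\gamma$ is a multiple of the diagonal of the Green function of $\gamma-L$.) The function $\mu$ is positive, nondecreasing, and comparable to $\sqrt\gamma$ for large $\gamma$. Neither $\lambda_1$ nor $\mu$ depends on $g\in\cH$, and for each $\gamma>\lambda_1$ and $\eps>0$,
\begin{equation}\label{phi}
|\ln\phi^\pm_\gamma(y)\pm\mu(\gamma)y|\le\eps|y|+C_\eps\qquad(y\in\R,\ g\in\cH).
\end{equation}
Put $p_0=\lim_{\gamma\downarrow\lambda_1}\mu(\gamma)\ge0$.

\begin{defn}
Let $L_p\phi=e^{-px}L(e^{px}\phi)$, and let $\mathcal A$ be the set of $\phi\in C^2(\R)$ with $0<\inf\phi\le\sup\phi<\infty$. As in \cite{LZ}, the generalized principal eigenvalues are
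\begin{align*}
\underline\lambda(p)&=\sup\{\lambda:\ L_p\phi\ge\lambda\phi\text{ on $\R$ for some }\phi\in\mathcal A\},\\
\overline\lambda(p)&=\inf\{\lambda:\ L_p\phi\le\lambda\phi\text{ on $\R$ for some }\phi\in\mathcal A\}.
\end{align*}
\end{defn}

We write $k(s,x,y)=k(s,y,x)$ for the kernel of $e^{sL}$.

\begin{prop}\label{pH}
For $|p|>p_0$ we have $\underline\lambda(p)=\overline\lambda(p)=:H(p)$, and $H(\pm\mu(\gamma))=\gamma$. On $(p_0,\infty)$ the function $H$ is $C^1$, increasing and strictly convex. For each $|p|>p_0$ and $\eps>0$,
\begin{equation}\label{growth}
C_\eps^{-1}e^{(H(p)-\eps)s}\le\int_\R k(s,x,y)e^{p(y-x)}dy\le C_\eps e^{(H(p)+\eps)s}
\end{equation}
for all $s>0$, $x\in\R$ and $g\in\cH$.
\end{prop}

Define
$$w^*=\inf_{p>p_0}\frac{H(p)}p,\qquad \overline w=\frac{\lambda_1}{p_0}\in[w^*,\infty].$$
We make the standing assumption
\begin{equation}\tag{H}
w^*<\overline w .
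\end{equation}
This is the hypothesis of the existence theorem in \cite{NR}. It holds if $L$ has a positive almost periodic eigenfunction, and in every medium after a large constant is added to $c$; see \cite{NR}.

Under (H), the infimum is attained at a unique $p^*>p_0$, and $H'(p^*)=w^*$. The ratio $H(p)/p$ decreases strictly on $(p_0,p^*]$ and increases strictly afterwards. For $w\in[w^*,\overline w)$, let $p_w\in(p_0,p^*]$ solve $H(p_w)=wp_w$. We put $\lambda_w=wp_w$ and $\lambda^*=w^*p^*$.

\begin{defn}
An entire solution $u$ is a \emph{front with mean speed $w$} if there is $X:\R\to\R$ such that $u(t,X(t)+x)$ tends to $1$ as $x\to-\infty$ and to $0$ as $x\to+\infty$, uniformly in $t$, and
$$\frac{X(t)-X(s)}{t-s}\to w\quad\text{as }t-s\to\infty.$$
It is a \emph{critical front} if $w=w^*$.
\end{defn}

We use two known results on \eqref{eq}.
\begin{itemize}
\item[(S)] For every nonzero initial datum and every $w\in(0,w^*)$, the solution tends to $1$ as $t\to\infty$, uniformly on $|x|\le wt$ \cite{BN,NR}.
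\item[(E)] For every $w\in[w^*,\overline w)$ there is a front with mean speed $w$ \cite{NR}.
\end{itemize}

\begin{thm}\label{t1}
Let $w\in[w^*,\overline w)$. For each $g\in\cH$ there is exactly one front $U^w(t,x;g)$ with mean speed $w$ and $U^w(0,0;g)=1/2$. Every front with mean speed $w$ is a time shift of it. The map $g\mapsto U^w(\cdot,\cdot;g)$ is continuous from $\cH$ to $C^1_{loc}(\R^2)$, and
$$U^w(t,x;g)=\Theta(t-T(x),x).$$
Here $T'$ is almost periodic with mean $1/w$. The profile $\Theta(z,x)$ is increasing in $z$, tends to $0$ and $1$ as $z\to-\infty$ and $z\to+\infty$ uniformly in $x$, and is almost periodic in $x$ uniformly in $z$.
\end{thm}

We write $U^+$ for the normalized critical front of \eqref{eq}. The reflected medium has the same function $H$, so there is also a critical front $U^-$ moving to the left.

\begin{thm}\label{t2}
Let $u$ solve \eqref{eq} for $t>0$, with a nonzero measurable datum $0\le u_0\le1$ such that
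$$\limsup_{x\to+\infty}\frac1x\ln\int_x^{x+1}u_0(y)dy\le-p^*.$$
Then there is a function $\tau$ with $\tau(t)/t\to1$ and
$$\lim_{t\to\infty}\ \sup_{x\ge0}|u(t,x)-U^+(\tau(t),x)|=0.$$
\end{thm}

For $\gamma\ge\lambda_1$, the positive solutions of $L\phi=\gamma\phi$ with $\phi(0)=1$ form a segment, which may be a single point when $\gamma=\lambda_1$. Let $\Phi\subset C(\R)$ be the set of endpoints of all these segments, and let $\gamma(\phi)$ be the eigenvalue of $\phi\in\Phi$. For $\gamma>\lambda_1$ the endpoints are $\phi_\gamma^\pm$. We use the following representation theorem \cite{KT,P}.
\begin{itemize}
\item[(R)] Every nonnegative solution of $v_t=Lv$ in $(-\infty,0)\times\R$ equals
$$v_m(t,x)=\int_\Phi e^{\gamma(\phi)t}\phi(x)\,dm(\phi)$$
for a unique nonnegative Borel measure $m$ on $\Phi$.
\end{itemize}
In particular, $v_m\le v_{m'}$ implies $m\le m'$.

If $v\ge0$ solves $v_t=Lv$ in $\R^2$, let $\cN v$ be the decreasing limit, as $r\to-\infty$, of the solutions of \eqref{eq} equal to $\min\{1,v\}$ at time $r$. It is an entire solution, and it is the largest subsolution of \eqref{eq} below $\min\{1,v\}$.

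\begin{defn}
A \emph{triple} $(m,h_+,h_-)$ consists of $h_\pm\in[-\infty,\infty)$ and a measure $m$ on $\{\phi\in\Phi:\gamma(\phi)<\lambda^*\}$ whose restriction $m|_{\gamma_0}$ to $\{\gamma\le\gamma_0\}$ is finite for each $\gamma_0<\lambda^*$. Put
$$u_m=\lim_{\gamma_0\uparrow\lambda^*}\cN v_{m|_{\gamma_0}}.$$
The \emph{superposition} $u_{m,h_+,h_-}$ is the smallest entire solution above $u_m$, $U^+(\cdot+h_+,\cdot)$ and $U^-(\cdot+h_-,\cdot)$. A shift by $-\infty$ means the zero function.
\end{defn}

The superposition is the increasing limit, as $r\to-\infty$, of the solutions equal to the maximum of the three functions at time $r$.

\begin{thm}\label{t3}
The map $(m,h_+,h_-)\mapsto u_{m,h_+,h_-}$ is a bijection from the set of triples other than $(0,-\infty,-\infty)$ with $u_m\not\equiv1$ onto the set of nontrivial entire solutions of \eqref{eq}. The condition $u_m\not\equiv1$ holds whenever $m$ is finite. In particular, every nontrivial entire solution is an increasing limit of superpositions with finite $m$.
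\end{thm}

\begin{rem}
If $m$ is a point mass at $\phi^+_{\lambda_w}$, with $w^*<w<\overline w$, the proofs show that $u_m$ is a time shift of $U^w$. Thus Theorem \ref{t3} is the almost periodic form of the conjecture in \cite{HN}. The fronts $U^w$ with $w\downarrow w^*$ show that $p^*$ cannot be lowered in Theorem \ref{t2}. We do not treat the case $w^*=\overline w$, and we give no explicit test for $u_m\not\equiv1$ when $m$ is infinite. We claim no novelty for constant or periodic coefficients.
\end{rem}

\section{Properties of the generalized principal eigenvalues}

\begin{proof}[Proof of Proposition \ref{pH}]
Write $\phi_\gamma=\phi^+_\gamma$ and $\sigma_\gamma=\phi_\gamma'/\phi_\gamma$. Integrating the derivative of the Wronskian over $(x,\infty)$ gives
$$a(x)(\sigma_\gamma-\sigma_{\gamma'})(x)=(\gamma'-\gamma)\int_x^\infty\frac{\phi_\gamma(y)\phi_{\gamma'}(y)}{\phi_\gamma(x)\phi_{\gamma'}(x)}dy.$$
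So $\sigma_\gamma$ decreases in $\gamma$. By \eqref{phi}, for $\gamma,\gamma'$ in a compact subset of $(\lambda_1,\infty)$ the integral lies between two positive constants. Hence $\sigma_\gamma$ is locally Lipschitz and strictly decreasing in $\gamma$, uniformly in $x$. Taking mean values and letting $\gamma'\to\gamma$, we find that $\mu'(\gamma)$ is the mean value of
$$\frac1{a(x)}\int_x^\infty\exp\Big(2\int_x^y\sigma_\gamma\Big)dy.$$
Thus $\mu'$ is positive, continuous and strictly decreasing. The inverse of $\mu$ is therefore $C^1$, increasing and strictly convex on $(p_0,\infty)$.

Fix $\gamma$, and let $\chi$ be the bounded solution of the discounted equation
$$\eps\chi+\chi'=\sigma_\gamma+\mu(\gamma).$$
The right side is almost periodic with mean zero. Hence $\zeta=-\eps\chi$ and $\zeta'$ tend to $0$ uniformly as $\eps\to0$. We have $e^\chi\in\mathcal A$ and
$$e^{-\chi}L_{-\mu(\gamma)}e^\chi=\gamma+(a\zeta)'+a\zeta(2\sigma_\gamma+\zeta).$$
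This shows $\overline\lambda(p)\le\gamma\le\underline\lambda(p)$ for $p=-\mu(\gamma)$. The same argument with $\phi^-_\gamma$ applies to $p=\mu(\gamma)$.

By the comparison principle, a test function with $L_p\phi\le\lambda\phi$ bounds the integral in \eqref{growth} from above by $Ce^{\lambda s}$. One with $L_p\phi\ge\lambda\phi$ bounds it from below by $C^{-1}e^{\lambda s}$. This gives $\underline\lambda\le\overline\lambda$ and \eqref{growth}. The bounds are uniform in $x$, so they pass to the hull.
\end{proof}

\begin{lemma}\label{conc}
For $|p|>p_0$ and $\delta>0$ there are $\eps,C>0$ such that
$$\int_{|y-x-H'(p)s|\ge\delta s}k(s,x,y)e^{p(y-x)+\eps|y-x|}dy\le Ce^{(H(p)-\eps)s}$$
for all $s>0$, $x\in\R$ and $g\in\cH$. In particular, the probability measure
$$\pi^\pm_{\gamma,s}(dy)=e^{-\gamma s}k(s,0,y)\phi^\pm_\gamma(y)dy$$
gives exponentially small mass to $\{|y\pm H'(\mu(\gamma))s|\ge\delta s\}$ as $s\to\infty$.
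\end{lemma}

\begin{proof}
For $\eta>0$, the indicator of the domain of integration is at most
$$\sum_\pm e^{\pm\eta(y-x-H'(p)s)-\eta\delta s}.$$
Fix $\eta$ so small that $H(p\pm\eta)\mp\eta H'(p)-\eta\delta<H(p)$. Then use $e^{\eps|z|}\le e^{\eps z}+e^{-\eps z}$ and \eqref{growth}, with $\eps$ small. The last assertion follows from \eqref{phi}.
\end{proof}

We also need standard facts on $v_t=Lv-b(t,x)v$ with $b$ bounded. Its kernel $P(t,x;r,y)$ has two-sided Gaussian bounds on bounded time intervals \cite{Ar}. Nonnegative solutions on $[t-1,t+h]\times\R$ satisfy the Harnack inequality
\begin{equation}\label{har}
v(t,x)\le v(t+h,y)\exp\big(C(1+h+|x-y|^2/h)\big).
\end{equation}
The kernel is totally positive \cite{KM}:
\begin{equation}\label{TP}
y\mapsto\frac{P(t,x_2;r,y)}{P(t,x_1;r,y)}\quad\text{is nondecreasing if }x_1<x_2.
\end{equation}
An \emph{upcrossing} of a function $z$ is a pair $x_1<x_2$ with $z(x_1)<0<z(x_2)$. Suppose that a bounded solution is initially nonnegative to the left of some point and nonpositive to its right. Then \eqref{TP} shows that it has no upcrossing at later times.

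\section{Proof of the uniqueness and almost periodicity of fronts}

\subsection{Bounds for all entire solutions}

\begin{prop}\label{shift}
Let $u$ be a nontrivial entire solution and $h>0$. Then $R(t,x)=u(t-h,x)/u(t,x)$ satisfies
$$e^{-\lambda^*h}\le R\le1,\qquad\limsup_{u(t,x)\to0}R(t,x)\le e^{-\lambda_1h}.$$
\end{prop}

\begin{proof}
Step 1: Limits at extremal points. By \eqref{har}, $R$ is bounded. Given points $(t_n,x_n)$, put
$$v_n=u(t_n+\cdot,x_n+\cdot)/u(t_n,x_n).$$
Along a subsequence, the translated media converge and $u(t_n+\cdot,x_n+\cdot)\to\tilde u$. We mark the limit coefficients with tildes. By \eqref{har} we may also assume $v_n\to v$ locally uniformly in $\{t<0\}$, and in $\R^2$ if $\inf R>0$.

Assume $\inf R>0$. Then $v>0$ and $\tilde u=\tilde u(0,0)v$. Let $\tilde R=v(\cdot-h,\cdot)/v$ and $\rho=\tilde R(0,0)$. The function $z=v(\cdot-h,\cdot)-\rho v$ solves
$$z_t-\tilde Lz+\tilde c\tilde uz=\tilde c\tilde u(1-\tilde R)v(\cdot-h,\cdot).$$
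Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\rho=\min\tilde R<1$;
\item[(b)] $\rho=\max\tilde R>1$;
\item[(c)] $\rho=\max\tilde R$ and $\tilde u=0$.
\end{itemize}
In (a) and (b), the right side has the sign of $z$ near the origin, so the strong maximum principle forces $\tilde u=0$. In all three cases it then gives $z=0$ for $t\le0$.

Write $\rho=e^{-\gamma h}$. The function $e^{-\gamma t}v$ is $h$-periodic for $t\le0$, and its time average $\phi>0$ solves $\tilde L\phi=\gamma\phi$. Hence $\gamma\ge\lambda_1$. By periodicity and \eqref{har}, $v\le Ce^{\gamma t}\phi$ for $t\le 0$, and $\phi(0)\le C$. If $\gamma>\lambda_1$, then \eqref{phi} gives
\begin{equation}\label{vb}
v(t,y)\le C_\eps e^{\gamma t+(\mu(\gamma)+\eps)|y|}\qquad(t\le0),
\end{equation}
where $C_\eps$ does not depend on the sequence.

Step 2: The lower bound. Suppose that $\rho:=\inf R<e^{-\lambda^*h}$. We claim that there are $\theta\in(0,1)$, $s>0$ and $\rho'\in(\rho,1)$ such that
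\begin{equation}\label{frac}
R(t,x)\le\rho'\quad\Longrightarrow\quad e^{sL}[u^\theta(t-s,\cdot)](x)\le\tfrac12u^\theta(t,x).
\end{equation}
Consider any sequence with $R(t_n,x_n)\to\rho$, and a limit $v$ as in Step 1.

If $\rho=0$, then $v(-h,0)=0$, so $v=0$ for $t\le-h$. Take $\theta=1/2$ and $s=h$.

If $\rho=e^{-\gamma h}$ with $\gamma>\lambda^*$, we are in case (a). Since $\gamma/\mu(\gamma)>w^*$, we can choose $\theta$ with $\lambda^*/\gamma<\theta<p^*/\mu(\gamma)$. Then \eqref{vb} gives $v^\theta(-s,y)\le Ce^{-\theta\gamma s+p^*|y|}$, where $\theta\gamma>H(p^*)$. We use \eqref{growth} and take $s$ large, independently of the sequence.

In both cases $e^{s\tilde L}[v^\theta(-s,\cdot)](0)\le1/4$. Let $k_n$ be the kernels of the translated media. The equation gives $\int k_n(s,0,y)v_n(-s,y)dy\le e^{s\|c\|_\infty}$. By H\"older's inequality, the integrals of $k_n(s,0,y)v_n^\theta(-s,y)$ have uniformly small tails. They therefore converge to a limit which is at most $1/4$. This proves \eqref{frac}.

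Now $z=(\rho'u-u(\cdot-h,\cdot))_+$ is a bounded subsolution of $z_t=Lz$, and $A=\sup z/u^\theta\le1$. At a point where $z>0$, \eqref{frac} gives
$$z(t,x)\le Ae^{sL}[u^\theta(t-s,\cdot)](x)\le\tfrac A2u^\theta(t,x).$$
Hence $A=0$ and $R\ge\rho'$, a contradiction.

Step 3: The upper bounds. If $\sup R>1$, a maximizing sequence leads to case (b) with $\gamma<0$, which is impossible. A sequence realizing the upper limit as $u\to0$ leads to case (c), and $\gamma\ge\lambda_1$ is the required bound.
\end{proof}

\begin{cor}\label{basic}
Let $u$ be a nontrivial entire solution.

{\rm(i)} For each $\eta>0$, $u_t$ is bounded below on $\{\eta\le u\le1-\eta\}$ by a positive constant independent of $u$ and $g$. Hence $u(T(x),x)=1/2$ defines a uniformly Lipschitz function $T$.

{\rm(ii)} Put $\ell(t,x)=T(x)-t$. Then $u\to1$ uniformly as $\ell\to-\infty$, and for $0<\lambda<\lambda_1$,
$$\tfrac12e^{-\lambda^*\ell}\le u\le C_\lambda e^{-\lambda\ell}\quad\text{on }\{\ell\ge0\}.$$

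{\rm(iii)} $|T(y)-T(x)|\le(1/w^*+\eps)|y-x|+C_\eps$ for every $\eps>0$.

{\rm(iv)} $u$ is a front with mean speed $w>0$ if and only if, for every $\eps>0$,
\begin{equation}\label{slope}
|T(y)-T(x)-(y-x)/w|\le\eps|y-x|+C_\eps\qquad(x,y\in\R).
\end{equation}
\end{cor}

\begin{proof}
If the bound in (i) fails, compactness and the strong maximum principle for $u_t\ge0$ produce a stationary solution $0<u<1$ in some medium of the hull. It is a bounded, strictly concave function of the variable $\int_0^x1/a$, which is impossible. The function $T$ is Lipschitz because $u_x$ is bounded. Part (ii) follows from (i) and Proposition \ref{shift}.

For (iii), fix $w\in(0,w^*)$. The pairs $(g,u)$ with $u$ entire and $u(0,0)=1/2$ form a compact set, on which each $T(y)$ is continuous. By (S), each pair has some $y\ge1$ with $T(y)<y/w$. By compactness, finitely many values of $y$ suffice. Translating and iterating, we get $T(y)-T(x)\le(y-x)/w+C$ for $y\ge x$. The same argument applies to the left.

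For (iv), a front satisfies $|X(T(x))-x|\le C$ and $|X(t)-X(s)-w(t-s)|\le\eps|t-s|+C_\eps$. This gives \eqref{slope}. Conversely, choose $X(t)$ with $T(X(t))=t$ and use (ii).
\end{proof}

\subsection{The tail of a front}

From now on, $P(t,x;r,y)$ and $P_{r,t}$ denote the kernel and the evolution operator of
\begin{equation}\label{lin}
v_t=Lv-cuv,
\end{equation}
where $u$ is the entire solution under consideration. Note that $P\le k$ and that $u$ itself solves \eqref{lin}. In this subsection $u$ is a front with mean speed $w\in[w^*,\overline w)$.

\begin{lemma}\label{gain}
Suppose that $\lambda/w>p_0$ and $H(\lambda/w)>\lambda$. There are $s,N,\rho_0>0$ such that, whenever $\ell(t,x)\ge\rho_0$,
\begin{align}
\int_{|y-x|\le N}P(t,x;t-s,y)e^{-\lambda\ell(t-s,y)}dy&\ge3e^{-\lambda\ell(t,x)},\label{g1}\\
\int_{|y-x|\le N}P(t+s,y;t,x)e^{\lambda\ell(t+s,y)}dy&\ge3e^{\lambda\ell(t,x)}.\label{g2}
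\end{align}
\end{lemma}

\begin{proof}
Let $p=\lambda/w$ and $N=(H'(p)+1)s$. Replace $P$ by $k$, and divide by the exponentials on the right. The left sides become
$$e^{-\lambda s}\int_{|y-x|\le N}k(s,x,y)e^{\mp\lambda(T(y)-T(x))}dy.$$
By \eqref{slope}, \eqref{growth} and Lemma \ref{conc}, both are at least $e^{(H(p)-\lambda)s-o(s)}$, uniformly in $x$. Here we used $H(-p)=H(p)$. Fix $s$ so that both exceed $4$.

As $\ell(t,x)\to\infty$, $u$ tends to $0$ uniformly on neighborhoods of $(t,x)$ of any fixed size. By Duhamel's formula and the Gaussian bounds, $k-P$ then tends to $0$ uniformly on the domains of integration.
\end{proof}

\begin{prop}\label{tail}
For every $\lambda\in(0,\lambda_w)$ we have $u\le C_\lambda e^{-\lambda\ell}$ on $\R^2$.
\end{prop}

\begin{proof}
Let $\Lambda\ge\lambda_1$ be the supremum of the exponents for which such a bound holds, and suppose $\Lambda<\lambda_w$. Then $p_0<\Lambda/w<p_w$, so Lemma \ref{gain} applies with $\lambda=\Lambda$. For $Z\ge1$ and $\delta\in(0,\Lambda)$, put
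$$W(z)=\min\{e^{(\Lambda+\delta)z},Ze^{(\Lambda-\delta)z}\},\qquad I(t)=\int_\R u(t,x)W(\ell(t,x))dx.$$
By \eqref{slope}, the sets $\{x:j\le\ell(t,x)\le j+1\}$ have uniformly bounded measure. So $\sup_tI(t)<\infty$ by the definition of $\Lambda$.

In \eqref{g2} the difference $\ell(t+s,y)-\ell(t,x)$ is bounded. Hence, for a small $\delta$ independent of $Z$, \eqref{g2} remains true with $W(\ell)$ in place of $e^{\lambda\ell}$ and $2$ in place of $3$. Therefore
$$I(t+s)\ge2\int_{\ell(t,x)\ge\rho_0}u(t,x)W(\ell(t,x))dx\ge2I(t)-C,$$
with $C$ independent of $Z$. Taking suprema gives $I\le C$. Letting $Z\to\infty$ and using \eqref{har}, we obtain $u\le Ce^{-(\Lambda+\delta)\ell}$, a contradiction.
\end{proof}

\subsection{A Liouville theorem at the minimal speed}

\begin{lemma}\label{mom}
Let $\cC$ be a convex cone of nonnegative functions on $\R^2$, and let $B$ be a linear map on its span. Suppose that $B$ and $K-B$ map $\cC$ into itself, for some constant $K>0$. Then, for $v\in\cC$ and $(t,x)\in\R^2$, there is a measure $\nu\ge0$ on $[0,K]$ with $B^nv(t,x)=\int z^nd\nu(z)$ for all $n\ge0$.
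\end{lemma}

\begin{proof}
We have $B^i(K-B)^jv(t,x)\ge0$ for all $i,j\ge0$. This is the hypothesis of Hausdorff's moment theorem.
\end{proof}

For a bounded function $f$ and a bounded nonnegative function $S$ on $\R^2$, we write
$$\Pi f(t)=\lim_{r\to-\infty}P_{r,t}f(r),\qquad GS(t)=\int_{-\infty}^tP_{r,t}S(r)dr.$$
If $f\ge0$ is a supersolution of \eqref{lin}, the limit is decreasing and solves \eqref{lin}. If $f$ is a subsolution with $0\le f\le Cu$, the limit is increasing and solves \eqref{lin}.

\begin{prop}\label{liou}
Let $u$ be a critical front. Then
\begin{equation}\label{Bu}
\Pi\big(u(\cdot-h,\cdot)\big)=e^{-\lambda^*h}u\qquad(h\ge0).
\end{equation}
Moreover, every solution $v$ of \eqref{lin} on $\R^2$ with $0\le v\le Cu$ is a multiple of $u$.
\end{prop}

\begin{proof}
Let $\cC$ be the cone of such solutions $v$.

Step 1: Time shifts. Let $v\in\cC$ and $h>0$. Since $u_t\ge0$, the function $v(\cdot-h,\cdot)$ is a supersolution of \eqref{lin}. Put $B_hv=\Pi(v(\cdot-h,\cdot))$. By \eqref{har},
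$$0\le B_hv\le v(\cdot-h,\cdot)\le K_hv,$$
so Lemma \ref{mom} applies. By induction, $B_h^nv\le Cu(\cdot-nh,\cdot)$. Proposition \ref{tail} then shows that $\nu$ is carried by $[0,e^{-\lambda^*h}]$. Hence
\begin{equation}\label{Bv}
B_hv\le e^{-\lambda^*h}v.
\end{equation}
For $v=u$, the opposite inequality follows from Proposition \ref{shift}. This proves \eqref{Bu}.

Write $f^-=f(\cdot-1,\cdot)$ and $\beta=e^{-\lambda^*}$, and put
$$S=c(u-u^-)u^-,\qquad D=u^--\beta u.$$
For $v\in\cC$ and $q=v/u$, we have $(\partial_t-L+cu)v^-=Sq^-$. Duhamel's formula, \eqref{Bu} and \eqref{Bv} give
\begin{equation}\label{riesz}
v^-\le\beta v+G(Sq^-),\qquad D=GS,\qquad\Pi D=0.
\end{equation}

By Corollary \ref{basic}, $S$ has a positive infimum on each set $\{0\le\ell\le\rho\}$. The Gaussian lower bound shows that $D=GS$ has a positive infimum on each set $\{|\ell|\le\rho\}$. Also $D\to1-\beta$ as $\ell\to-\infty$. Thus $\one_{\{\ell\le\rho\}}\le C_\rho D$, and
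\begin{equation}\label{escape}
\Pi\one_{\{\ell\le\rho\}}=0\quad\text{for every }\rho.
\end{equation}

Step 2: The region far ahead of the front contributes little to $GS$. Let
$$F=e^{-3\lambda^*\ell/2}\one_{\{\ell\ge0\}}.$$
Corollary \ref{basic}(ii) gives $F\le2e^{-\lambda^*\rho/2}u+\one_{\{\ell\le\rho\}}$ for all $\rho>0$. So $\Pi F=0$.

Since $H(3p^*/2)>3\lambda^*/2$, we can use \eqref{g1} with $\lambda=3\lambda^*/2$. Increase $\rho_0$ so that $\ell(t-s,y)\ge0$ on the domain of integration. Using also the lower bound for $S$ on $\{0\le\ell\le\rho_0\}$, we find that everywhere
$$2F(r)\le P_{r-s,r}F(r-s)+CS(r).$$
Apply $P_{r,t}$ and integrate over $-n<r<t$. After cancellation,
$$\int_{-n}^tP_{r,t}F(r)dr\le\int_{-n-s}^{-n}P_{r,t}F(r)dr+CD(t).$$
Letting $n\to\infty$ gives $GF\le CD$. By Proposition \ref{tail}, $S\le Cu^2\le Ce^{-7\lambda^*\ell/4}$. Therefore
\begin{equation}\label{tight}
G(S\one_{\{\ell>\rho\}})\le Ce^{-\lambda^*\rho/4}D\qquad(\rho>0).
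\end{equation}

Step 3: The case where $q=v/u$ is nondecreasing in $x$. Subtracting a multiple of $u$, we may assume $\inf_{\R^2}q=0$. We first show that, for each $\rho$,
\begin{equation}\label{small}
\sup\{q(r,x):\ell(r,x)\le\rho\}\to0\quad\text{as }r\to-\infty.
\end{equation}
If $\ell(r,x)\le\rho$, then \eqref{slope} gives $\ell(r,y)\le\rho+C$ for all $y\le x$. Hence
$$v(r,\cdot)\ge q(r,x)\big(u(r,\cdot)-\one_{\{\ell(r,\cdot)\le\rho+C\}}\big).$$
Apply $P_{r,t_0}$ at a point $x_0$ and use \eqref{escape}. The upper limit in \eqref{small} is then at most $q(t_0,x_0)$. Since $(t_0,x_0)$ is arbitrary, \eqref{small} follows.

Let $\eps>0$. By \eqref{tight} and \eqref{small}, there is $t_\eps$ such that $G(Sq^-)\le\eps D$ for $t\le t_\eps$. By \eqref{riesz}, the function $z=v-\eps u$ satisfies $z^-\le\beta z$ for $t\le t_\eps$. Thus $z(t_\eps-n,\cdot)\le Ce^{-\lambda^*n}$. Since $z$ solves \eqref{lin},
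$$z(t,\cdot)\le Ce^{-\lambda^*n}e^{(t-t_\eps+n)L}1$$
for large $n$. The right side tends to $0$, by \eqref{growth} with exponents $\pm p$, $p\in(p_0,p^*)$. So $v\le\eps u$ for every $\eps$, and $v=0$.

Step 4: The general case. Fix $t_0$ and $x_1<x_2$. For $r<t_0$, consider the probability densities
$$f_i^r(y)=P(t_0,x_i;r,y)u(r,y)/u(t_0,x_i).$$
By \eqref{TP} there is $y_r$ with $\|f_2^r-f_1^r\|_{L^1}=2\int_{y_r}^\infty(f_2^r-f_1^r)$. Put
$$v_r(t)=P_{r,t}\big(u(r)\one_{(y_r,\infty)}\big).$$
Then $v_r/u$ takes values in $[0,1]$, is nondecreasing in $x$ by \eqref{TP}, and
$$\|f_2^r-f_1^r\|_{L^1}=2\frac{v_r}u(t_0,x_2)-2\frac{v_r}u(t_0,x_1).$$
By Step 3, every locally uniform limit of $v_r$ as $r\to-\infty$ is a multiple of $u$. So the $L^1$ distance tends to $0$.

For any $v\in\cC$ we have $q(t_0,x_i)=\int f_i^r(y)q(r,y)dy$. It follows that $q$ does not depend on $x$. By the same formula it does not depend on $t$.
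\end{proof}

\subsection{Completion of the proof of Theorem \ref{t1}}

\begin{proof}[Proof of Theorem \ref{t1}]
Step 1: Uniqueness for $w=w^*$. Let $u_1,u_2$ be critical fronts, shifted so that $u_1(0,0)=u_2(0,0)$. Let $u$ be the smallest entire solution above both. Sums of solutions are supersolutions, so
$$\max\{u_1,u_2\}\le u\le u_1+u_2.$$
Hence $T-\min\{T_1,T_2\}$ is bounded, and $u$ is a critical front by Corollary \ref{basic}(iv).

Each $u_i$ is a supersolution of \eqref{lin}. By Proposition \ref{liou}, $\Pi u_i=\kappa_iu$, where $\kappa_i\in[0,1]$ and $\kappa_1+\kappa_2\ge1$.

Claim: if $\kappa_i=e^{-\lambda^*h}$ with $h\in[0,\infty)$, then $u_i=\tilde u:=u(\cdot-h,\cdot)$.

By \eqref{Bu}, the functions $u_i-\kappa_iu$ and $\tilde u-\kappa_iu$ are nonnegative and are annihilated by $\Pi$. So $z=|u_i-\tilde u|$ satisfies $\Pi z=0$. Let $\tilde P$ and $\tilde\Pi$ be the operators associated with $\tilde u$. We have
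$$z_t\le Lz-c\tilde uz,\qquad z\le u\le e^{\lambda^*h}\tilde u.$$
Proposition \ref{liou}, applied to $\tilde u$, gives $z\le\tilde\Pi z=\kappa\tilde u$ for some $\kappa\ge0$. Since $P\le\tilde P$,
$$0\le\kappa\kappa_iu=\Pi(\kappa\tilde u-z)\le\tilde\Pi(\kappa\tilde u-z)=0.$$
Thus $\kappa=0$ and $z=0$, which proves the claim.

If both $\kappa_i$ are positive, then $u_1$ and $u_2$ are time shifts of $u$. If, say, $\kappa_2=0$, then $\kappa_1=1$ and $u_1=u\ge u_2$. In either case $u_1$ and $u_2$ are ordered. They agree at $(0,0)$, so they are equal.

Step 2: Uniqueness for $w>w^*$. Let $u$ be a front with mean speed $w$, and let $\lambda_w<\lambda<\min\{2\lambda_w,wp^*\}$. Then $H(\lambda/w)<\lambda$. By \eqref{growth} and \eqref{slope}, there is $\delta>0$ such that
$$e^{sL}e^{-\lambda\ell(t-s,\cdot)}\le Ce^{-\delta s}e^{-\lambda\ell(t,\cdot)}.$$
Proposition \ref{tail} gives $u^2\le Ce^{-\lambda\ell}$. Hence
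$$Z(t)=\int_0^\infty e^{sL}[cu^2(t-s)]ds$$
satisfies $Z\le C_\lambda e^{-\lambda\ell}$, and $e^{sL}Z(t-s)\to0$ as $s\to\infty$.

The function $v=u+Z$ solves $v_t=Lv$. Apply Lemma \ref{mom} to the shift by $h$ on the cone of nonnegative solutions of this equation. The Cauchy--Schwarz inequality gives $v(t-h,x)^2\le v(t,x)v(t-2h,x)$, so $\ln v$ is convex in $t$. By the bounds on $u$ and $Z$, its slope is at least $\lambda_w$ at $t=-\infty$ and at most $\lambda_w$ at $t=+\infty$. So the slope is constant. Since $v(t,+\infty)=0$, after a time shift we have $v=e^{\lambda_wt}\phi^+_{\lambda_w}$.

For two fronts normalized in this way, $u_1-u_2=Z_2-Z_1$. Therefore
$$|u_1-u_2|(t)\le e^{sL}(Z_1+Z_2)(t-s)\to0\quad\text{as }s\to\infty.$$

Step 3: Almost periodicity. Take a front $u$ given by (E), in the medium $g_0=(a,c)$. The closure of the set of pairs
$$\big(g_0\cdot y,\ u(\cdot+T(y),\cdot+y)\big),\qquad y\in\R,$$
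is compact in $\cH\times C^1_{loc}(\R^2)$ and projects onto $\cH$. Its elements are normalized fronts, which satisfy \eqref{slope} and Proposition \ref{tail} with common constants. By uniqueness the projection is one-to-one. Hence its inverse $g\mapsto U^w(\cdot,\cdot;g)$ is continuous.

For the front in the medium $g$, uniqueness also gives
$$\Theta(z,x)=U^w(z,0;g\cdot x),\qquad T'(x)=-\frac{U^w_x}{U^w_t}(0,0;g\cdot x).$$
The limits of $\Theta$ as $z\to\pm\infty$ are uniform by Corollary \ref{basic}(i). So both expressions are continuous functions of $g\cdot x\in\cH$, the first one uniformly in $z$. They are therefore almost periodic.
\end{proof}

\section{Proof of the convergence to the critical front}

The next proposition is stated for sequences, because it is also used in Section \ref{sclass}.

\begin{prop}\label{steep}
Let $s_n\to\infty$, and let $u_n$ be solutions for $t>-s_n$ in media $g_n\to g$. Assume that $u_n$ converges locally uniformly to a nontrivial entire solution $u_\infty$. Assume also that, for some $\eps_n\to0$,
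\begin{equation}\label{up}
u_n(t,y)\le\exp\big(\lambda^*t-p^*y+\eps_n(s_n+|y|)\big)\qquad(y\in\R)
\end{equation}
at $t=-s_n$. Then the following hold.

{\rm(i)} Let $w\in(w^*,\overline w)$, $\tau\in\R$ and $z_n=u_n(0,\cdot)-U^w(\tau,\cdot;g_n)$. There are no points $x_n<y_n$, both $o(s_n)$, with
$$\limsup z_n(x_n)<0<\liminf z_n(y_n).$$

{\rm(ii)} $u_\infty$ is a critical front.
\end{prop}

\begin{proof}
(i) By \eqref{growth}, after changing $\eps_n$, the bound \eqref{up} holds for all $t\in[-s_n,0]$. Fix a small $\delta>0$. For $s\in[s_n/2,s_n]$, let
$$I(s)=\{y:|y+w^*s|\le\delta s_n\}.$$
Apply Lemma \ref{conc} with $p=-p^*$. If $|f|$ is bounded by the right side of \eqref{up} at $t=-s$, it gives
\begin{equation}\label{irr}
\int_{\R\setminus I(s)}k(s,x,y)|f(y)|dy\to0\quad\text{for }x=o(s_n).
\end{equation}

First take $s=(1/2+\delta)s_n$. Since $u_n(0,0)$ stays away from $0$, so does $\int_{I(s)}k(s,0,y)u_n(-s,y)dy$. By \eqref{growth},
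$$\int_{I(s)}k(s,0,y)dy\le e^{p^*\delta s_n+o(s_n)}.$$
So, for large $n$, we have $u_n(-s,\cdot)\ge e^{-2p^*\delta s_n}$ at some point of $I(s)$. By \eqref{har},
$$u_n(-s_n/2,\cdot)\ge e^{-C\delta s_n}\quad\text{on }I:=I(s_n/2),$$
where $C$ does not depend on $\delta$.

Let $V_n(t,y)=U^w(t+\tau,y;g_n)$. At time $-s_n/2$ and on $I$, the function $\ell$ of this front is at least
$$\Big(\frac12-\frac{w^*}{2w}-\frac\delta w\Big)s_n-o(s_n).$$
By Proposition \ref{tail}, we can fix $\delta$ so small that $V_n\le u_n$ there for large $n$.

Let $\tilde u_n$ be the solution which at time $-s_n/2$ equals $1$ to the left of $I$, $u_n$ on $I$, and $0$ to the right of $I$. Then $(\tilde u_n-V_n)(0,\cdot)$ has no upcrossing. The function $|\tilde u_n-u_n|$ is a subsolution of $z_t=Lz$. At time $-s_n/2$ it vanishes on $I$ and obeys the bound \eqref{up}. By \eqref{irr}, it tends to $0$ at $(0,x_n)$ and $(0,y_n)$. This proves (i).

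(ii) Apply (i) to the time shifts of $u_n$. We find that $u_\infty(t,\cdot)-U^w(\tau,\cdot;g)$ has no upcrossing, for all $t,\tau$ and all $w\in(w^*,\overline w)$.

Let $T$ be the level function of $u_\infty$. Fix $x$, and choose $\tau$ with $U^w(\tau,x;g)=3/4$. Then $u_\infty(T(x),y)\le U^w(\tau,y;g)$ for $y\ge x$. By Proposition \ref{tail} and \eqref{slope}, for every $p\in(p_0,p_w)$,
$$u_\infty(T(x),y)\le Ce^{-p(y-x)}\qquad(y\in\R),$$
with $C$ independent of $x$. By \eqref{growth},
$$u_\infty(T(x)+s,y)\le C_\eps e^{(H(p)+\eps)s-p(y-x)}\qquad(s\ge0).$$
For $s=(T(y)-T(x))_+$ the left side is at least $1/2$. Since $T$ is Lipschitz, it follows that
$$T(y)-T(x)\ge\frac p{H(p)+\eps}(y-x)-C\qquad(y\ge x).$$
As $w$ can be taken close to $w^*$, the coefficient can be made arbitrarily close to $1/w^*$. Together with Corollary \ref{basic}(iii), this is \eqref{slope} with $w=w^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
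By the Gaussian upper bound, $u(1,x)\le C_pe^{-px}$ for every $p\in(p_0,p^*)$. By \eqref{growth}, $u\to0$ uniformly on $x\ge wt$ for each $w>w^*$. In view of (S), for large $t$ there is $x(t)\ge0$ with $u(t,x(t))=1/2$, and $x(t)/t\to w^*$. Define $\tau(t)$ by $U^+(\tau(t),x(t))=1/2$. Then $\tau(t)/t\to1$.

Let $t_n\to\infty$, and put $u_n=u(t_n+\cdot,x(t_n)+\cdot)$ and $g_n=(a,c)\cdot x(t_n)$. Along any convergent subsequence, Proposition \ref{steep} applies with $s_n=t_n-1$. By its part (ii) and Theorem \ref{t1},
$$u_n(0,\cdot)-U^{w^*}(0,\cdot;g_n)\to0\quad\text{locally uniformly}.$$

It remains to show that $u_n(0,y_n)\to0$ if $y_n\to+\infty$, and that $u_n(0,y_n)\to1$ if $y_n\to-\infty$ with $y_n\ge-x(t_n)$. If $|y_n|/t_n$ stays away from $0$, this follows from the first paragraph. If $y_n=o(t_n)$, apply Proposition \ref{steep}(i) to the points $0$ and $y_n$, with $\tau=1$ in the first case and $\tau=-1$ in the second.
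\end{proof}

\section{Proof of the classification of entire solutions}\label{sclass}

For $r<0$ and $\xi>0$ we write
$$E_r[f]=\int_\R k(-r,0,y)f(r,y)dy,\qquad Q_\xi=\{(r,y):|y|\le\xi|r|\}.$$
Limits of $E_r$ are taken as $r\to-\infty$, and $\kappa$ denotes a small positive constant. Note that $E_r[v_m]=m(\Phi)$. For every entire solution $u$,
\begin{equation}\label{dom}
E_r[(v-u)_+]\to0\quad\Longrightarrow\quad\cN v\le u.
\end{equation}
Indeed, $z=(\cN v-u)_+$ is a subsolution of $z_t=Lz$. So $E_r[z]$ is nonincreasing in $r$, and it must vanish.

\subsection{Estimates below the minimal speed}

\begin{lemma}\label{slow}
Let $m$ be a finite measure carried by $\{\gamma\le\gamma_0\}$, where $\lambda_1\le\gamma_0<\lambda^*$, and let $v=v_m$.

{\rm(i)} There is $\xi<w^*$, depending only on $\gamma_0$, with $E_r[v\one_{Q_\xi^c}]\le Ce^{\kappa r}$.

{\rm(ii)} $E_r[v-\cN v]\to0$.

{\rm(iii)} Let $V^\pm$ be time shifts of $U^\pm$. If $f$ is the minimum of any two of $v,V^+,V^-$, then $E_r[f]\to0$.
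\end{lemma}

\begin{proof}
Let $\phi\in\Phi$, $\gamma'>\gamma(\phi)$ and $\psi=\phi^+_{\gamma'}$. The Wronskian $a\psi^2(\phi/\psi)'$ is decreasing. If it were negative somewhere, $\phi/\psi$ would become negative. Hence $\phi/\phi^+_{\gamma'}$ is nondecreasing. Likewise $\phi/\phi^-_{\gamma'}$ is nonincreasing.

(i) Fix $\gamma'\in(\gamma_0,\lambda^*)$ and $\xi\in(H'(\mu(\gamma')),w^*)$. Let $\gamma(\phi)\le\gamma_0$. By the monotonicity just proved, the probability measure $e^{\gamma(\phi)r}k(-r,0,y)\phi(y)dy$ has smaller left tails than $\pi^+_{\gamma',-r}$ and smaller right tails than $\pi^-_{\gamma',-r}$. Apply Lemma \ref{conc} and integrate with respect to $m$.

(ii) By (H), we can cover $[\lambda_1,\gamma_0]$ by finitely many intervals $[\gamma,\gamma')$ with $\gamma>w^*\mu(\gamma')$. If $\gamma(\phi)$ lies in such an interval, then $\phi\le\max\{\phi^+_{\gamma'},\phi^-_{\gamma'}\}$. So \eqref{phi} gives $v\le Ce^{\kappa r}$ on $Q_{w^*}$. With (i), we obtain
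$$E_r[v\min\{1,v\}]\le Ce^{\kappa r}.$$
Let $\hat u$ be the solution equal to $\min\{1,v\}$ at time $r_0<r$. By Duhamel's formula,
$$E_r[v-\hat u]=E_{r_0}[(v-1)_+]+\int_{r_0}^rE_{r'}[c\hat u^2]dr'\le Ce^{\kappa r},$$
because $(v-1)_+$ and $\hat u^2$ are at most $v\min\{1,v\}$. Let $r_0\to-\infty$.

(iii) Proposition \ref{tail} and \eqref{slope} give $V^+(r,y)\le C_\eps e^{\lambda^*r-p^*y+\eps(|r|+|y|)}$. By Lemma \ref{conc}, $E_r[V^+\one_{\{y\ge-\xi|r|\}}]\to0$. Symmetrically, $E_r[V^-\one_{\{y\le\xi|r|\}}]\to0$. Combine these with (i).
\end{proof}

\begin{lemma}\label{cone}
Let $u$ be a nontrivial entire solution and $0<\xi<w^*$. There are $\xi'<w^*$, $r_1<0$ and $C,\kappa>0$ such that the following holds for all sufficiently negative $r_0$. Let $\hat u\le u$ be an entire solution, and let $v$ solve $v_t=Lv$ with $v=\hat u\one_{Q_\xi}$ at time $r_0$. Then
$$v(0,0)\le2E_{r_1}[\hat u],\qquad E_r[v\one_{Q_{\xi'}^c}]+E_r[(v-\hat u)_+]\le Ce^{\kappa r}\quad(r_0<r<0).$$
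\end{lemma}

\begin{proof}
Choose $\gamma<\lambda^*$ and $\xi'$ with $\xi<H'(\mu(\gamma))<\xi'<w^*$. For $r_0<r<0$, put
$$A(y)=\int_{z<-\xi'|r|}\frac{k(-r,0,z)k(r-r_0,z,y)}{k(-r_0,0,y)}dz.$$
By \eqref{TP}, $A$ is nonincreasing. By Lemma \ref{conc},
$$\int A\,d\pi^+_{\gamma,-r_0}=\pi^+_{\gamma,-r}(z<-\xi'|r|)\le Ce^{\kappa r}.$$
The same lemma gives $\pi^+_{\gamma,-r_0}(y\le-\xi|r_0|)\ge1/2$ for large $|r_0|$. Hence $A(y)\le2Ce^{\kappa r}$ for $y\ge-\xi|r_0|$. With the symmetric bound, this gives
$$E_r[v\one_{Q_{\xi'}^c}]\le Ce^{\kappa r}v(0,0).$$
By Corollary \ref{basic}(ii),(iii), we have $u\le Ce^{\kappa r}$ on $Q_{\xi'}$. So $E_r[uv]\le Ce^{\kappa r}v(0,0)$.

Let $z$ solve $z_t=Lz-c\hat uz$ with the same datum as $v$. Then $z\le\min\{\hat u,v\}$, and
$$E_r[(v-\hat u)_+]\le E_r[v-z]=\int_{r_0}^rE_{r'}[c\hat uz]dr'\le Ce^{\kappa r}v(0,0).$$
Fix $r_1$ with $Ce^{\kappa r_1}\le1/2$. Since $E_{r_1}[v]=v(0,0)$, we get $v(0,0)\le2E_{r_1}[\hat u]\le2E_{r_1}[1]$. The remaining bounds follow.
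\end{proof}

\subsection{Completion of the proof of Theorem \ref{t3}}

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemma \ref{slow}(ii), a triple other than $(0,-\infty,-\infty)$ gives a nonzero solution. A superposition is at most the sum of its three parts, so it differs from $1$ when $u_m$ does. For finite $m$ we have $u_m\le v_m$, hence $u_m\not\equiv1$. It remains to show that each nontrivial entire solution $u$ comes from exactly one triple.

Step 1: The measure. Take $\xi_j\uparrow w^*$ and $r_n\to-\infty$. Let $v^j_n$ and $z^j_n$ be the solutions of $v_t=Lv$ and of \eqref{lin}, respectively, which equal $u\one_{Q_{\xi_j}}$ at time $r_n$. By Lemma \ref{cone} and \eqref{har}, we may assume that, for each $j$, $v^j_n\to v^j$ in $\{t<0\}$ and $z^j_n\to z^j$ in $\R^2$, locally uniformly.

By (R), $v^j=v_{m^j}$ with $m^j$ increasing in $j$. Lemma \ref{cone} and Fatou's lemma show that $m^j$ is finite and that, for some $\xi_j'<w^*$,
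\begin{equation}\label{vj}
E_r[v^j\one_{Q_{\xi_j'}^c}]\to0,\qquad E_r[(v^j-u)_+]\to0.
\end{equation}
By the first limit and Lemma \ref{conc}, $m^j$ gives no mass to the set where $\gamma>\lambda_1$ and $H'(\mu(\gamma))>\xi_j'$. So $m^j$ is carried by $\{\gamma\le\gamma_j\}$ for some $\gamma_j<\lambda^*$, and $v^j$ extends to $\R^2$.

Let $m=\lim m^j$. Fix $\gamma_0<\lambda^*$, and take $\xi$ from Lemma \ref{slow}(i). By that lemma, \eqref{vj} and Lemma \ref{cone},
$$m^j(\gamma\le\gamma_0)\le\limsup E_r[u\one_{Q_\xi}]<\infty.$$
So $m|_{\gamma_0}$ is finite. Moreover,
$$\limsup E_r[(v_{m|_{\gamma_0}}-u)_+]\le(m-m^j)(\gamma\le\gamma_0),$$
which tends to $0$ as $j\to\infty$. By \eqref{dom}, $u_m\le u$.

Since $z^j\le\min\{u,v^j\}$, the function $z^j$ is a subsolution of \eqref{eq}, and $z^j\le\cN v^j\le u_m$. Let $z\le u_m$ be the increasing limit of the $z^j$. It solves \eqref{lin}.

Step 2: The critical parts. Choose $n(j)\to\infty$ so fast that $z^j_{n(j)}\to z$, and put $s_j=-r_{n(j)}$. Start \eqref{eq} and \eqref{lin} at time $-s_j$ from the data $u\one_{\{\mp y>\xi_js_j\}}$. Along a subsequence the solutions converge, to $u^\pm$ and $z^\pm$ respectively. By comparison and linearity,
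$$z^\pm\le u^\pm\le u,\qquad u=z+z^++z^-.$$
The data defining $u^+$ satisfy \eqref{up}, because $\xi_j\to w^*$. By Proposition \ref{steep}(ii) and Theorem \ref{t1}, $u^+=U^+(\cdot+h_+,\cdot)$ for some $h_+\in[-\infty,\infty)$. By reflection, $u^-=U^-(\cdot+h_-,\cdot)$.

Let $\bar u=u_{m,h_+,h_-}$. Then $u-\bar u$ is a nonnegative subsolution of \eqref{lin}. Since $\bar u\ge\max\{z,z^+,z^-\}$,
\begin{align*}
u-\bar u&\le\min\{z,z^+\}+\min\{z,z^-\}+\min\{z^+,z^-\}\\
&\le2(z-z^j)+\min\{v^j,u^+\}+\min\{v^j,u^-\}+\min\{u^+,u^-\}.
\end{align*}
Apply $P_{r,0}$ at $x=0$ and let $r\to-\infty$. Since $P\le k$, Lemma \ref{slow}(iii) gives
$$(u-\bar u)(0,0)\le2(z-z^j)(0,0).$$
Letting $j\to\infty$ and using the strong maximum principle, we obtain $u=\bar u$.

Step 3: No mass escapes to $\lambda^*$. Now let $(m,h_+,h_-)$ be any triple representing $u$. Take $\gamma_j\uparrow\lambda^*$, and put $v_j=v_{m|_{\gamma_j}}$ and
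$$\hat u_j=\lim_{i\to\infty}\cN(v_i-v_j)\le u.$$
The solutions $\hat u_j$ decrease to an entire solution $\hat u_\infty$. We claim that $\hat u_\infty=0$.

The map $\cN$ is concave, because convex combinations of solutions of \eqref{eq} are subsolutions. Let $h>0$, $K=e^{\lambda^*h}$ and $i\ge j$. Then $(v_i-v_j)(\cdot+h,\cdot)\le K(v_i-v_j)$, so
$$\cN(v_i-v_j)(\cdot+h,\cdot)\le\cN\big(v_j+K(v_i-v_j)\big)\le\cN v_j+K(\cN v_i-\cN v_j).$$
Let $i\to\infty$ and then $j\to\infty$. We get $\hat u_\infty(\cdot+h,\cdot)\le u_m<1$ for every $h>0$. By Corollary \ref{basic}, $\hat u_\infty=0$.

Step 4: Uniqueness of the triple. Write $V^\pm=U^\pm(\cdot+h_\pm,\cdot)$. Sums of nonnegative supersolutions are supersolutions, so
\begin{equation}\label{sum}
u\le V^++V^-+v_j+\hat u_j.
\end{equation}
Suppose that $(m',h'_+,h'_-)$ also represents $u$.

Assume $h'_+>h_+$, and let $V=U^+(\cdot+h'_+,\cdot)\le u$. By \eqref{sum},
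$$V\le V^++\min\{V,V^-\}+\min\{V,v_j\}+\min\{V,\hat u_j\}.$$
The last term is a supersolution of \eqref{eq} below $V$. It is therefore a supersolution of the equation \eqref{lin} associated with $V$. Apply the evolution operator of that equation from time $r$ to time $0$, and let $r\to-\infty$. By \eqref{Bu} and Lemma \ref{slow}(iii),
$$V(0,0)\le e^{\lambda^*(h_+-h'_+)}V(0,0)+\hat u_j(0,0).$$
This contradicts Step 3. By symmetry, $h'_\pm=h_\pm$.

Finally, let $v'=v_{m'|_{\gamma_0}}$, and take $\xi$ from Lemma \ref{slow}(i). We have $\cN v'\le\min\{v',u\}$. So \eqref{sum} gives
$$(v'-v_j)_+\le(v'-\cN v')+\sum_\pm\min\{v',V^\pm\}+v'\one_{Q_\xi^c}+\hat u_j\one_{Q_\xi}.$$
By Lemmas \ref{slow} and \ref{cone},
$$\limsup E_r[(v'-v_j)_+]\le\eps_j:=2E_{r_1}[\hat u_j],$$
and $\eps_j\to0$ by Step 3. As $r\to-\infty$, the functions $e^{(t-r)L}(v'-v_j)_+(r)$ increase to a solution of $v_t=Lv$ in $\{t<0\}$. By (R) it equals $v_{\nu_j}$ for a measure $\nu_j$ of mass at most $\eps_j$. From $v'\le v_j+v_{\nu_j}$ we get $m'|_{\gamma_0}\le m+\nu_j$. Letting $j\to\infty$ and then $\gamma_0\uparrow\lambda^*$ gives $m'\le m$. By symmetry, $m'=m$.
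\end{proof}

\end{document}
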